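# Lagrangian microlocalization on symplectic stacks

Claude

*Autonomous unpublished manuscript*

**Abstract.** We attach a category of perverse microsheaves to every 0-shifted symplectic derived Artin stack with a Liouville form, and a microlocalization functor to every exact Lagrangian in it. On a cotangent stack these are the twisted perverse sheaves on the base and the perverse pullbacks of Khan, Kinjo, Park and Safronov. This proves their Lagrangian microlocalization conjecture.

## Introduction

The vanishing cycles of a perverse sheaf $F$ on a complex manifold $B$ with respect to a function $f$ depend only on the behaviour of $F$ near the graph of $df$ in $T^*B$. This suggests that they are a special case of an operation involving a symplectic space and a Lagrangian, but no cotangent fibration. We construct this operation for derived Artin stacks.

### Perverse pullbacks

Let $\pi\colon L\to B$ carry an oriented relative exact $(-1)$-shifted symplectic structure. The main theorem of Khan, Kinjo, Park and Safronov [KKPS] attaches to it a perverse $t$-exact functor $\pi^\varphi$, given locally by vanishing cycles. When $B$ is a point it produces the Donaldson–Thomas sheaf of [BBDJS].

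By [P, Corollary 3.1.3], the symplectic structure on $\pi$ amounts to an exact Lagrangian $L\to T^*B$. Choosing orientations only locally gives a functor
$$\pi^\varphi\colon \mathrm{Perv}^{K_B}(B)\longrightarrow \mathrm{Perv}^{K_L}(L),$$
where a superscript denotes the twist by the gerbe of square roots of a line bundle.

### Perverse microsheaves

Perverse microsheaves were defined on projectivized cotangent bundles by Waschkies [W]. Côté, Kuo, Nadler and Shende [CKNS] defined them on contact and conic symplectic manifolds. For smooth Lagrangians, Gunningham and Safronov [GS] relate their Hom sheaves to Donaldson–Thomas sheaves.

The introduction of [KKPS] conjectures that such a category exists on every 0-shifted symplectic derived Artin stack $S$ with a $\mathbb G_m$-action of weight one. It also conjectures that perverse pullback extends from $T^*B$ to all such $S$.

### Lagrangian microlocalization

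The next theorem, which combines Theorems 3.5, 4.1 and 4.2, proves this conjecture. The group action is needed only in its last part.

**Theorem A.** *Let $S$ be a derived Artin stack with a one-form $\lambda$ such that $d\lambda$ is 0-shifted symplectic. There is a stack of linear categories $\mathbb P_S$ on $S$, with global sections $\mathbb P\mathrm{erv}(S)$. For every exact Lagrangian $\ell\colon L\to S$ there is a functor*
$$\mu_{L/S}\colon \mathbb P\mathrm{erv}(S)\longrightarrow \mathrm{Perv}^{K_L}(L).$$
*They have the following properties.*

1. *The germ of $\mu_{L/S}\mathcal F$ at $x$ depends only on the germ of $\mathcal F$ at $\ell(x)$.*
2. *For every derived Artin stack $B$, the zero section gives an equivalence $\mu_{B/T^*B}\colon\mathbb P\mathrm{erv}(T^*B)\cong\mathrm{Perv}^{K_B}(B)$. In particular, the target of $\mu_{L/S}$ is $\mathbb P\mathrm{erv}(T^*L)$.*
3. *Under this equivalence, $\mu_{L/T^*B}$ is the perverse pullback along $L\to B$.*
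4. *If $\lambda$ comes from a $\mathbb G_m$-action of weight one, then $\mathbb P\mathrm{erv}(S)$ is abelian and $\mu_{L/S}$ is exact.*

As a consequence, perverse pullbacks do not depend on the cotangent fibration. An isomorphism $T^*B_1\cong T^*B_2$ compatible with the Liouville forms induces an equivalence $\mathrm{Perv}^{K_{B_1}}(B_1)\cong\mathrm{Perv}^{K_{B_2}}(B_2)$. Corresponding objects have the same perverse pullback to every exact Lagrangian.

As in Joyce's theory of d-critical loci [J], the proof uses a classical shadow of the derived structure. If $Z$ is smooth over $S$, then $2\dim T_zZ-\operatorname{rk}(d\lambda)_z$ is locally constant. This condition alone gives local embeddings of $Z$ into a standard contact manifold, a singular version of Gotay's theorem [Go]. The space of these embeddings has the homotopy type of a complex symplectic group.

Several ideas come from earlier work:

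- Gluing microsheaves by contact isotopies is taken from [NS], and the use of the 2-connectedness of the symplectic group from [CKNS].
- Gluing vanishing cycles by isotopies of charts goes back to [BBDJS]; see also [HHR].
- Generating functions for derived Lagrangians appear in [JS].

We do not discuss Verdier duality or products for general $S$. For manifolds our local models are those of [CKNS], but we do not compare the two gluings.

### Conventions

Coefficients lie in a field $R$. Derived Artin stacks may be higher and are locally of finite presentation over $\mathbb C$. We write $\dim$ and $K$ for the rank and determinant of the cotangent complex, and work on one connected component at a time. For a derived affine scheme $\mathfrak Z$, the letter $Z$ denotes the analytic space of its classical truncation.

Perverse sheaves are analytically constructible. Statements about $\pi^\varphi$ concern the algebraically constructible ones, on which it is defined. We identify a holomorphic covector $\xi$ with the real covector $-\operatorname{Re}\xi$, and put $\varphi_g(G)=\Gamma_{\{\operatorname{Re}g\le0\}}(G)|_{g=0}$.

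For a line bundle $N$ and a linear stack $\mathcal A$, let $\mathcal A^N$ be the stack of maps from the gerbe of square roots of $N$ to $\mathcal A$ that send $-1$ to $-1$.

## 1. Microsheaves

### 1.1. Microsheaves in families

Let $X$ and $T$ be complex manifolds. Write covectors on $X\times T$ as $(\xi,s,\sigma)$, with $\xi\in T^*X$ and $\sigma\in T^*_sT$.

For an open set $\Omega\subset T^*X\times T$, take the quotient of the bounded derived $\infty$-category of sheaves on $X\times T$ by the objects whose microsupport has no point over $\Omega$. Let $\mu sh_{X/T}$ be the associated sheaf of categories. When $T$ is a point this is the usual $\mu sh_X$, with Hom sheaves $\mu hom$ [KS, 6.1.2]. By the estimate [KS, 6.4.4], inverse image along any $T'\to T$ induces a base change functor.

**Lemma 1.1.** *For $\xi\ne0$, the functor $\mathrm{pr}^*\colon\mu sh_{X,\xi}\to\mu sh_{X/T,(\xi,s)}$ is fully faithful. Its image consists of the germs represented by a sheaf $G$ such that $\sigma=0$ on $SS(G)$ over a neighbourhood of $(\xi,s)$.*

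*Proof.* Replace $T$ by a small ball. By [KS, 6.3.1 and 5.4.4], both $\mathrm{pr}^*$ and $\mathrm{pr}_*$ descend to the quotients attached to $\Omega_0\subset T^*X$ and $\Omega_0\times T$. The unit of the adjunction is invertible, which gives full faithfulness.

Let $G$ be as in the statement. By [KS, 6.6.2] there are maps $G\leftarrow G'\to\mathrm{pr}^*F$ that are invertible near $(\xi,s,0)$. Choose a small closed convex conic neighbourhood $C$ of this covector in its cotangent fibre. The refined cut-off lemma [KS, 6.1.4] gives a map $G''\to G'$, invertible on the interior of $C$. Moreover, in that fibre, $SS(G'')\setminus0$ lies in any prescribed conic neighbourhood of $(C\cap\{\sigma=0\})\setminus0$.

Take this neighbourhood so thin that it meets $\mathbb R_{\ge0}\xi\times T_s^*T$ only in the interior of $C$. The rays in this half-space form a compact set. Hence, over a neighbourhood of $(\xi,s)$, the microsupports of $G''$, $G$ and $\mathrm{pr}^*F$ lie where the two maps from $G''$ are invertible. Their cones therefore vanish in $\mu sh_{X/T,(\xi,s)}$. ∎

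Let $\chi_s$ be a holomorphic family of homogeneous symplectic transformations defined near $\mathbb C^*\xi$, with $\chi_{s_0}=\mathrm{id}$. Cutting off the Hamiltonians of radial paths extends it to a compactly supported family on the cosphere bundle.

By [GKS, Theorem 3.7 and Remark 3.9], after shrinking $T$ there is an autoequivalence $\Phi$ of sheaves on $X\times T$ that commutes with base change and is the identity over $s_0$. It moves microsupports by
$$(\xi,s,\sigma)\longmapsto\bigl(\chi_s\xi,\ s,\ \sigma-\theta(\partial_s\chi_s\xi)\bigr),$$
where $\theta$ is the canonical one-form.

We call a germ *$\chi$-flat* if it has the form $\Phi\,\mathrm{pr}^*F$. By Lemma 1.1, this means that it has a representative whose microsupport locally satisfies $\sigma=-\theta(\partial_s\chi_s)$.

**Lemma 1.2.** *If $A$ and $G$ are $\chi$-flat, then $\mu hom(A,G)$, viewed on $T^*X\times T$, is locally constant along the trajectories of $\chi$ and commutes with base change. If $A=R_{\{\operatorname{Re}g\le0\}}$, the same holds for $\varphi_g(G)$.*

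*Proof.* Apply $\Phi^{-1}$. By Lemma 1.1 and [KS, 4.4.7], the Hom sheaves in $\mu sh_{X/T}$ and in $\mu sh_{X\times T}|_{\sigma=0}$ are both pulled back from $T^*X$. So they agree, and they commute with base change.

By [KS, 4.3.2 and 4.4.3], the map $a\mapsto\varphi_g(a)(1)$ identifies the restriction of $\mu hom(A,G)$ along $dg$ with $\varphi_g(G)$. It is compatible with the base change maps. ∎

### 1.2. Perverse microsheaves

A microsheaf on a $\mathbb C^*$-invariant open subset of $T^*X\setminus X$ is *perverse* if its support is a complex analytic Lagrangian and it is generically a finite sum of copies of $R_Y[\dim Y]$, for a submanifold $Y$. We use the following results of [W, §§5–7] and [CKNS].

- **(P1)** Perverse microsheaves form an abelian stack on $\mathbb P^*X$. It is the heart of a $t$-structure detected by generic microstalks.
- **(P2)** If the projectivized support is finite over $X$ near a point, the microsheaf is represented there by a perverse sheaf.
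- **(P3)** The fibres $\Phi_s$ of the functor above preserve perversity. No shift occurs, since the inertia index of three complex Lagrangian planes is zero [KS, §7.5].

Let $J_n=\{\tau=1\}\subset T^*(\mathbb C^n\times\mathbb C)$, with coordinates $(q,p,t)$ and form $\theta=dt+p\,dq$. A *strict transformation* is a local automorphism of $J_n$ preserving $\theta$. Let $\mathcal P_n\subset\mu sh|_{J_n}$ be the full substack of objects $F$ such that $F[n]$ is locally the restriction of a perverse microsheaf.

**Lemma 1.3.** *$\mathcal P_n$ is a stack of ordinary categories, and its morphisms are determined at generic points of supports. The functor $F\mapsto F\boxtimes R_{\mathbb C^k}$ identifies its inverse image with the part of $\mathcal P_{n+k}$ supported where the $k$ new momenta vanish.*

*Proof.* A generic Lagrangian plane in $\mathbb C^{2n}$ meets a given $n$-dimensional cone only at the origin. So a generic linear symplectic transformation puts two given supports in the position of (P2). For perverse sheaves, $\mu hom(F,G)[\dim X]$ is perverse [KS, 10.3.20]. Hence $\mu hom(F,G)$ lies in nonnegative degrees, and its $H^0$ has no sections with support of dimension less than $\dim X$. The last assertion follows from [KS, 4.4.7 and 6.6.2]. ∎

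### 1.3. Gluing

A *system of choices* $\mathcal C$ on an analytic space $Y$ assigns a set to each open $O\subset Y\times T$, functorially in $O$ and in the manifold $T$. Its *stalk* at $y$ is the simplicial set of germs of choices along $\{y\}\times\Delta^k$, where $\Delta^k\subset\mathbb C^k$ is the real simplex.

A *flat family of stacks* assigns to each choice a stack on $O$ that is locally pulled back from $Y$, compatibly with base change. Flat families of objects or morphisms of a stack $\mathcal A$ on $Y$ are defined in the same way, using $\mathrm{pr}^{-1}\mathcal A$.

**Lemma 1.4.**

1. *A flat family of stacks, objects or morphisms descends uniquely to $Y$ if the stalks of $\mathcal C$ are, respectively, 2-connected, simply connected or connected.*
2. *Suppose that the stalks are connected and that each choice determines a trivialization $\nu$ of a line bundle $N$. Consider a flat family of objects whose monodromy along every loop is $(-1)^w$, where $w$ is the winding number of $\nu$. Then it descends uniquely to $\mathcal A^N$.*

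*Proof.* By proper base change [L, §7.3.1], pullback identifies stacks on an open set $V\subset Y$ with stacks on $V\times\Delta^k$ that are locally pulled back from $V$. A flat family therefore defines a map from the realization of the simplicial presheaf of choices to the sheaf of stacks, objects or morphisms. These sheaves are respectively 2-, 1- and 0-truncated, which proves (1).

For (2), fix a local square root of $N$. Tensor the family with the torsor of isomorphisms from this root to the root defined by $\nu$. The monodromy becomes trivial, so the family descends. ∎

We compute homotopy types with three standard observations.

- A holomorphic homotopy induces a simplicial homotopy.
- Analytic simplices in a manifold compute its homotopy type, by subdivision.
- Forgetting a choice is a weak equivalence if, over every simplex, the possible choices are nonempty and closed under affine combinations.

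Functions are extended over $\{y\}\times\Delta^k$ by Cartan's Theorem B.

**Remark 1.5.** We will meet local isomorphisms indexed by charts whose vectors of dimensions form a directed set. Suppose that passing to a larger chart changes the isomorphism by a constant depending only on the two vectors. Ignoring charts where the objects vanish, these constants form a 1-cocycle on a directed set. Such a cocycle is a coboundary. After rescaling by a function of the dimensions, the isomorphisms are therefore compatible.

## 2. Liouville spaces

### 2.1. Charts

Let $Z$ be an analytic space, locally embedded in a manifold $V$ with ideal $I$. A *one-form* on $Z$ is an object of the Picard stack of $[I/I^2\to\Omega_V|_Z]$. Thus it is locally a form on $V$, and an isomorphism $\beta\to\beta'$ is an $h\in I/I^2$ with $\beta'-\beta-dh\in I\Omega_V$.

If $e,e'$ are two extensions to $V$ of a map from $Z$ to a manifold, the two pullbacks of a form $\beta$ are identified by $\beta(e'-e)\in I/I^2$. In families we use forms relative to $T$.

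**Definition 2.1.** A *Liouville space of rank $n$* is an analytic space $Z$ with a one-form $\lambda$ such that
$$2\dim T_zZ-\operatorname{rk}(d\lambda)_z=2n\qquad\text{for all }z\in Z.$$
A *chart* is a locally defined map $c=(q,p,t)\colon Z\to J_n$ such that $(q,p)$ is an immersion, together with an isomorphism $c^*\theta\cong\lambda$.

The rank condition says that $T_zZ$ is coisotropic in $\mathbb C^{2n}$ in every chart.

**Proposition 2.2.** *Any two families of charts differ locally by a family of strict transformations. The stalks of the system of charts have the homotopy type of $Sp_{2n}(\mathbb C)$.*

*Proof.* **Existence.** Take an embedding $Z\subset V$ minimal at $z$ and a form $\lambda_V$ representing $\lambda$. Choose functions $x_1,\dots,x_r$ whose differentials give a basis of $(\ker(d\lambda)_z)^*$. Then $\lambda_V+\sum w_i\,dx_i$ has nondegenerate differential on $V\times\mathbb C^r$ near $(z,0)$. This manifold has dimension $2n$, and Darboux's theorem gives a chart.

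The translations $(q+a,\ p+b,\ t-bq+e)$ form a contractible group acting simply transitively on $J_n$. So we may restrict to charts with $c(z)=0$. Fix one, and let $I$ be the ideal of $Z$ in $\mathbb C^{2n}$.

**Transitivity.** Let $c'$ be a family over a simplex, or a germ of a family. By Witt's theorem we may assume that its $(q,p)$-part has the same differential at $z$ as that of $c$. The required linear maps can be chosen in families, since the pointwise stabilizer of $T_zZ$ is a vector group.

Extend $c'$ to a map $\psi(q,p,t)=(\bar\psi(q,p),\,t+h(q,p))$ with $d\bar\psi_0=1$. The isomorphism $c'^*\theta\cong c^*\theta$ is given by an element of $I$, which we absorb into $h$. Then $\alpha=\psi^*\theta-\theta$ lies in $I\Omega$, and the isomorphism is zero.

Put $\theta_r=\theta+r\alpha$ for $r\in[0,1]$. Define $v_r$ by $\theta_r(v_r)=0$ and $\iota_{v_r}d\theta_r=-\alpha$. This is possible because $(d\alpha)_0=0$. The coefficients of $v_r$ lie in $I$, and $\theta(v_r)\in I^2$. So its flow $\rho_r$ fixes $Z$ and does not change the isomorphism of one-forms. Since $\rho_r^*\theta_r=\theta$, the map $\psi\rho_1$ is strict and carries $c$ to $c'$.

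**The stabilizer.** A strict transformation $(q',p',t+h)$ fixes $c$ exactly when
$$q'-q\in I,\qquad p'-p\in I,\qquad h+p(q'-q)\in I^2.$$
Its linear part then fixes a coisotropic subspace pointwise, so it is unipotent. Hence $\bar q=(q+q')/2$ and $\bar p=(p+p')/2$ are coordinates. The function $\Sigma=h+\bar p(q'-q)$ satisfies
$$d\Sigma=(q'-q)\,d\bar p-(p'-p)\,d\bar q,$$
and the conditions above become $\Sigma\in I^2$.

Conversely, every $\Sigma\in I^2$ arises in this way. Indeed, $(T_zZ)^\perp$ is isotropic, so the linear part of the Hamiltonian field of $\Sigma$ has square zero, and the equations can be solved for $(q',p')$. Thus the stabilizer is parametrized by $I^2$ and is contractible.

Finally, the group of strict germs fixing $0$ is the group of symplectic germs of $(\mathbb C^{2n},0)$. It retracts onto $Sp_{2n}(\mathbb C)$ by rescaling. ∎

### 2.2. Microsheaves on Liouville spaces

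For a family of charts $c$ over $T$, let $\mathcal P_c$ be the substack of $c^{-1}\mu sh_{\mathbb C^{n+1}/T}$ defined by two conditions. The fibres must lie in $\mathcal P_n$. Locally there must be a representative whose microsupport lies in the complex cone over
$$\{(c_s(z),\ s,\ -\theta(\partial_sc_s(z)))\}.$$

Write locally $c_s=\chi_sc_{s_0}$, with $\chi_{s_0}=\mathrm{id}$. By Lemma 1.1 and (P3), the functor $\Phi\,\mathrm{pr}^*$ identifies $\mathcal P_c$ with the pullback of $\mathcal P_{c_{s_0}}$. So the stacks $\mathcal P_c$ form a flat family. Since $Sp_{2n}(\mathbb C)$ is 2-connected, Lemma 1.4 descends it to a stack $\mathbb P_Z$ on $Z$.

If $g\colon Z'\to Z$ is smooth of relative dimension $k$, then $(Z',g^*\lambda)$ is a Liouville space of rank $n+k$.

**Proposition 2.3.** *There are equivalences $g^{-1}\mathbb P_Z\cong\mathbb P_{Z'}^{K_{Z'/Z}}$, coherently compatible with composition.*

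*Proof.* Choose a chart $c$ of $Z$ and relative coordinates $x\colon Z'\to\mathbb C^k$. They give the chart $(q,x;\,p,0;\,t)$ of $Z'$ and the trivialization $dx_1\wedge\dots\wedge dx_k$ of $K_{Z'/Z}$. By Lemma 1.3, $F\mapsto F\boxtimes R$ is a flat family of equivalences. The stalks of this system of choices have the homotopy type of $Sp_{2n}\times GL_k$.

By Lemma 1.4(2), it remains to show that rotating one coordinate has monodromy $\varepsilon=-1$. We may assume $k=1$ and work at a generic point of the support. Choosing $c$ to straighten the support, we reduce to $F=R_{\{t=0\}}$.

Let $SL_2$ act on $x$ and its momentum, by strict transformations fixing the origin. As $SL_2$ is 2-connected, the germs
$$F_1=R_{\{t=0\}},\qquad F_2=R_{\{t+x^2/2=0\}}$$
extend to flat families over it. Let $(a_1,b_1)$ and $(a_2,b_2)$ be the images of the vectors $(1,0)$ and $(1,1)$, so that $a_1b_2-a_2b_1=1$. On $\{a_j\ne0\}\cong\mathbb C^*\times\mathbb C^2$ we have
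$$F_j\cong R_{\{t+b_jx^2/2a_j=0\}}\otimes\mathcal L_j$$
for a rank one local system $\mathcal L_j$. The monodromy of $\mathcal L_1$ is $\varepsilon^{\pm1}$.

By Lemma 1.2, the stalks of $\mu hom(F_1,F_2)$ at the origin form a local system on $SL_2$, which must be trivial. Where $a_1a_2\ne0$, it is the tensor product of $\mathcal L_1^{-1}\otimes\mathcal L_2$ with the vanishing cycles of $-x^2/2a_1a_2$. Consider the loop
$$(a_1,b_1)=(\zeta,0),\qquad (a_2,b_2)=(1,\zeta^{-1}),\qquad|\zeta|=1.$$
Along it $\mathcal L_2$ has trivial monodromy, while the vanishing cycles have monodromy $-1$. Hence $\varepsilon=-1$.

For a composite, choose a chart and both sets of relative coordinates. The two functors then agree, and these choices have connected stalks. Lemma 1.4(1) gives the composition isomorphism. Its associativity can be checked on a single choice, where it is clear. ∎

### 2.3. Extension to stacks

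Let $(S,\lambda)$ be as in Theorem A.

**Lemma 2.4.** *Let $\mathfrak Z\to S$ be smooth, with $\mathfrak Z$ affine. Then $(Z,\lambda)$ is a Liouville space of rank $n=\frac12\dim S+\dim(\mathfrak Z/S)$. Locally there is a closed immersion of $\mathfrak Z$ into a smooth exact symplectic variety $M$ of dimension $2n$ such that $M\leftarrow\mathfrak Z\to S$ is an exact Lagrangian correspondence.*

*Proof.* The space $T_zZ$ surjects onto the symplectic space $H^0(\mathbb T_{S,z})$. So $\operatorname{rk}(d\lambda)_z=h^0(\mathbb T_{S,z})$. Smoothness and self-duality give
$$\dim(\mathfrak Z/S)=\dim T_zZ-\chi(\tau^{\le0}\mathbb T_{S,z}),\qquad 2\chi(\tau^{\le0}\mathbb T_{S,z})=\dim S+h^0(\mathbb T_{S,z}).$$
This proves the rank formula.

Take $M=V\times\mathbb A^r$ as in the existence step of Proposition 2.2, with $V$ algebraic. The immersion extends to $\mathfrak Z$ because $M$ is smooth. The two Liouville forms are homotopic on $\mathfrak Z$ because $H^0(\mathbb L_{\mathfrak Z})=\Omega_Z$.

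At $z$, the sequence $\mathbb T_{\mathfrak Z}\to\mathbb T_M\oplus\mathbb T_S\to\mathbb L_{\mathfrak Z}$ is short exact on each cohomology group. In nonzero degrees this follows from smoothness and self-duality. In degree zero the first map is injective, the second is its dual, and the rank formula gives exactness. So the correspondence is Lagrangian near $z$. ∎

**Definition 2.5.** By Proposition 2.3, the stacks $\mathbb P_Z^{K_{\mathfrak Z/S}}$ are compatible with inverse image along smooth morphisms over $S$. They define a stack $\mathbb P_S$ on $S$. Its category of global sections is $\mathbb P\mathrm{erv}(S)$.

Suppose that $\mathbb G_m$ acts on the symplectic form with weight one. The form is then canonically exact [KKPS, Proposition 6.1]. Contraction with the Euler field gives a Liouville form $\lambda$, whose pullback under the action map is $\tau\lambda$.

**Proposition 2.6.** *In this case $\mathbb P\mathrm{erv}(S)$ is abelian.*

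*Proof.* A chart $(q,p,t)$ for $\mathfrak Z\to S$ gives the chart $(q,t;\,\tau p,\tau;\,0)$ for the action map $\mathbb G_m\times\mathfrak Z\to S$. By [KS, 6.6.1], objects in this chart have the form $F\boxtimes R_{\{0\}}$, with $F$ a microsheaf on $T^*\mathbb C^{n+1}$. So, locally on $Z$ and up to shift, sections over $\mathbb C^*\times Z$ are the perverse microsheaves supported on the cone over $c(Z)$. They form an abelian category by (P1).

The maps $\mathfrak Z\to S/\mathbb G_m$ form a covering sieve of the smooth site. Hence $\mathbb P\mathrm{erv}(S)$ is the limit of these categories. The transition functors are exact, since exactness is detected at generic points of supports. ∎

## 3. Lagrangian microlocalization

### 3.1. Generating charts

An exact Lagrangian $\ell\colon L\to S$ comes with a function $u$ and a homotopy $du\simeq\ell^*\lambda$. Choose smooth morphisms $\mathfrak Z\to S$ and $\mathfrak Y\to L_{\mathfrak Z}:=L\times_S\mathfrak Z$ from affine derived schemes. Put
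$$D=\mathbb L_{\mathfrak Y/L_{\mathfrak Z}},\qquad \mathcal K=K_{\mathfrak Y}\otimes\det D=K_L\otimes K_{\mathfrak Z/S}\otimes(\det D)^{2}.$$

Let $c=(q,p,t)$ be a chart of $Z$. Choose $y\colon Y\to\mathbb C^m$ such that $(q,y)$ embeds $Y$ locally in $\mathbb C^{n+m}$, with ideal $I$. The isomorphism $d(u-t)\cong p\,dq$ selects an extension $f$ of $u-t$, unique modulo $I^2$, for which this isomorphism is zero. In particular $f_y\in I$, and $f_q=p$ on $Y$.

**Definition 3.1.** The triple $(c,y,f)$ is a *generating chart* if the derivatives $f_{y_i}$ generate $I$.

There are three commuting moves on generating charts.

- **(i)** Base change along a smooth $\mathfrak Z'\to\mathfrak Z$ and append relative coordinates to $q$.
- **(ii)** Pass to a smooth $\mathfrak Y'\to\mathfrak Y$ and append relative coordinates to $y$.
- **(iii)** Replace $(y,f)$ by $((w,y),\ w^2/2+f)$, with $w=0$ on $Y$.

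For $x\in Y$, let $N_x=\ker(dq\colon T_xY\to\mathbb C^n)$, viewed in $\mathbb C^m$ through $dy$.

**Lemma 3.2.**

1. *A triple $(c,y,f)$ is a generating chart near $x$ if and only if the Hessian $(f_{y_iy_j})$ is nondegenerate on $\mathbb C^m/N_x$.*
2. *A generating chart determines a trivialization $\nu$ of $\mathcal K|_{Y_{\mathrm{red}}}$, holomorphic in families and compatible with the three moves. It winds once along the loop $\zeta w^2/2+f$, $|\zeta|=1$.*

*Proof.* Take $M$ as in Lemma 2.4, so that $L_{\mathfrak Z}\to M$ is an exact Lagrangian. By Proposition 2.2, $c$ is induced by Darboux coordinates on $M$. We restrict all complexes to $Y$. The argument applies equally in families.

Let $\bar E_0$ and $\bar E$ be the cones of the maps $dq$ from $\mathcal O^n$ to $\mathbb L_{L_{\mathfrak Z}}$ and to $E=\mathbb L_{\mathfrak Y}$. The $dq_i$ span a Lagrangian subbundle of $\Omega_M$. So the Lagrangian structure gives a two-form $\omega$ of degree $-1$ inducing $\bar E_0^\vee[1]\cong\bar E_0$.

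Represent $\bar E$ by a complex $[\cdots\to E^{-1}\to\Omega_y]$, with $E^{-1}$ surjecting onto $I/I^2$. Here $\Omega_y$ is spanned by the $dy_i$, and $T_y$ is its dual. The image of $\omega$ in $\Lambda^2\bar E$ is represented by a map $b\colon T_y\to E^{-1}$.

The Lagrangian structure is the de Rham differential of the homotopy $du\simeq\ell^*\lambda$. Hence the image of $\omega$ in $\Lambda^2[I/I^2\to\Omega_y]$ is represented by $\sum f_{y_i}\otimes dy_i$. Two representatives differ by the boundary of an element of $\mathrm{Sym}^2(I/I^2)$, which lifts to $\mathrm{Sym}^2E^{-1}$. So we may assume that $b$ lifts $v\mapsto v(f)$.

Let $\bar H=[T_y\to\Omega_y]$ be the Hessian complex. We obtain a commutative square
$$\begin{array}{ccc}\bar E^\vee[1]&\longrightarrow&\bar E_0\\ \downarrow&&\downarrow\\ \bar H&\xrightarrow{(b,1)}&\bar E.\end{array}$$
The top arrow has cone $D^\vee[2]$, in degrees $\le-2$. The right arrow has cone $D$, in degrees $\ge0$. Therefore $N_x=H^{-1}(\bar E^\vee[1]_x)$ surjects onto $H^{-1}(\bar E_x)$.

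Suppose that the kernel of the Hessian at $x$ is $N_x$. Then $\bar H_x\to\bar E_x$ is bijective on $H^0$ and surjective on $H^{-1}$. So $b$ surjects onto $E^{-1}/dE^{-2}$, and the $f_{y_i}$ generate $I$ by Nakayama's lemma. The converse is immediate. This proves (1).

For a generating chart, both horizontal cones at $x$ lie in degrees $\le-2$, and both vertical arrows are isomorphisms on cohomology in degrees $\le-1$. By the five lemma, the horizontal cones are isomorphic. With $H=[T_y\to\Omega_{\mathbb C^{n+m}}]$ we obtain a triangle
$$H\longrightarrow E\longrightarrow D^\vee[2].$$
Thus $\det H\cong\mathcal K$. The coordinates trivialize $\det H$, and this defines $\nu$.

At a point, the determinant isomorphism depends only on the long exact sequence. In degree zero this sequence is the identity of $\Omega_{Y,x}$. In negative degrees it is the sequence of
$$\mathbb T_{\mathfrak Y/\mathfrak Z}[1]\longrightarrow\mathbb T_{L/S}[1]\cong\mathbb L_L\longrightarrow D^\vee[2].$$
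So $\nu$ is independent of $M$ and $b$. For fixed $(c,y)$, it is proportional to the discriminant of the Hessian or to its inverse. This gives the winding number.

Each move adds a standard direct summand to the triangle. It therefore preserves $\nu$ up to a sign depending only on dimensions. We remove these signs by Remark 1.5. ∎

### 3.2. Vanishing cycles

For a generating chart and $F\in\mathcal P_c$, put
$$\phi(F)=\bigoplus_{a\in\mathbb C}\varphi_{t+f-a}(F\boxtimes R_{\mathbb C^m})\big|_Y\,[n+m],$$
where $Y$ is embedded by $(q,t,y)$. Along $Y$, the covector $d(t+f)$ is $c\circ\ell$ with zero $y$-momenta. So $\phi(F)$ depends only on the microsheaf $F$ along $\ell(Y)$.

The sum is locally finite. Indeed, $\theta$ vanishes on the Legendrian support of $F$, so $u=t+f$ is locally constant on its preimage.

**Lemma 3.3.** *The functors $\phi$ form a flat family.*

*Proof.* Consider a family $(c_s,y_s,f_s)$ near $(x,s_0)$. Write $\eta$ for the momenta of $y$. A generating function determines a Legendrian
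$$\Lambda=\{t=-f,\ p=f_q,\ \eta=f_y\}\subset J_{n+m},$$
with $Y=\Lambda\cap\{\eta=0\}$ mapping to $J_n$ by $(q,p,t-u)$. The normalization of $f$ says that the identity $\theta|_\Lambda=-\eta\,dy$ induces the given isomorphism $\ell^*\lambda-du\cong0$.

This description is invariant under strict transformations of $J_n$. By Proposition 2.2 we may therefore make $c_s$ constant, and $\Lambda_s$ remains a graph for $s$ near $s_0$. A family of changes of the $y$-coordinates then makes the embedding of $Y$ constant.

Now $f_s-f_{s_0}\in I^2$. For $s$ near $s_0$ and $r\in[0,1]$, the $y$-derivatives of $f_{s,r}=f_{s_0}+r(f_s-f_{s_0})$ generate $I$. So we can solve $v(f_{s,r})=f_{s_0}-f_s$ with $v\in I\cdot T_y$. The flow of $v$ fixes $Y$ and makes $f_s$ constant.

Together these steps give strict transformations $\chi_s$ of $J_{n+m}$. They carry $\Lambda_{s_0}$ to $\Lambda_s$ and induce the identity of $Y$. They send $(c_{s_0}(z),y,0)$ to a point $(c_s(z),y',0)$.

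The last property shows that $F\boxtimes R$ is $\chi$-flat. Differentiating $t+f_s$ along the trajectories in $\Lambda_s$ gives $\partial_sf_s=-\theta(\partial_s\chi_s)$. So $R_{\{\operatorname{Re}(t+f-a)\le0\}}$ is also $\chi$-flat, and Lemma 1.2 applies. ∎

For arbitrary sheaves, the inclusion $\{\operatorname{Re}g\le0\}\times\{\operatorname{Re}g'\le0\}\subset\{\operatorname{Re}(g+g')\le0\}$ induces a Thom–Sebastiani map
$$\varphi_g(G)\boxtimes\varphi_{g'}(G')\longrightarrow\varphi_{g+g'}(G\boxtimes G')|_{g=g'=0}.$$
It is invertible for constructible sheaves [M]. Fix a generator of the vanishing cycles of $w^2/2$.

**Lemma 3.4.** *Let $m$ be at least the embedding dimension of $Y$. Then $\phi(F)$ is perverse, and the Thom–Sebastiani map for move (iii) is invertible. If $m$ is strictly larger, every loop of generating charts with fixed $c$ has monodromy $(-1)^w$, where $w$ is the winding number of $\nu$.*

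*Proof.* Fix $c$. By Lemma 3.2(1), the conditions on $(y,f)$ concern only the injection $N_x\to\mathbb C^m$ and the Hessian on its cokernel. Adding elements of $I^2$ changes this Hessian arbitrarily, and the remaining choices are affine. So the stalk has the homotopy type of $GL_m/O_r$, where $r=m-\dim N_x$. In particular it is connected.

By Lemma 3.3, the first two assertions are therefore independent of $(y,f)$ and invariant along paths of charts $c$. For generic $c$, (P2) represents $F[n]$ by a perverse sheaf. Its vanishing cycles are perverse [KS, 10.3.13]. They are supported on $Y$, because $d(t+f)$ must lie in $SS(F\boxtimes R)$. The Thom–Sebastiani map is invertible by [M].

For $r\ge1$, the map $\det^2\colon GL_m/O_r\to\mathbb C^*$ has simply connected fibre $SL_m/SO_r$. So the fundamental group is generated by a loop $\zeta w^2/2+f_0$. Its monodromy is $-1$ by Thom–Sebastiani, and $\nu$ winds once along it. ∎

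**Theorem 3.5.** *The functors $\phi$ glue to a functor $\mu_{L/S}\colon\mathbb P\mathrm{erv}(S)\to\mathrm{Perv}^{K_L}(L)$, which is local on $S$ and $L$. In the situation of Proposition 2.6 it is exact.*

*Proof.* Fix $(\mathfrak Z,\mathfrak Y)$ and a large $m$. For each family $c$ over $T$, apply Lemma 1.4(2) on $Y\times T$ to the choices $(y,f)$. By Lemmas 3.3 and 3.4, this gives a $\mathcal K$-twisted functor. By uniqueness it is compatible with base change in $T$.

We can then descend along the choices of $c$, which are simply connected. This gives
$$\ell^{-1}\mathbb P_Z\longrightarrow\mathrm{Perv}^{\mathcal K}_Y.$$
The Thom–Sebastiani maps descend in the same way and identify the results for different $m$.

Twist by $K_{\mathfrak Z/S}$. Since $\mathcal K\otimes K_{\mathfrak Z/S}$ differs from $K_L$ by a square, we obtain $\ell^{-1}\mathbb P_S|_Y\to\mathrm{Perv}^{K_L}_Y$. Shift this functor by $-\dim(\mathfrak Y/L)$.

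Moves (i) and (ii) preserve both $\nu$ and the total shift. Under these moves, smooth base change identifies the two functors. The choices involved are connected, so these identifications descend. They are transitive and commute with (iii), as one checks on a single chart. Smooth descent now gives $\mu_{L/S}$.

In the charts of Proposition 2.6, a short exact sequence is an exact triangle of microsheaves. The functor $\phi$ takes it to an exact triangle of perverse sheaves. This proves exactness. ∎

## 4. Comparison with perverse pullbacks

Let $S=T^*B$. In this section we omit the shifts that make objects perverse.

### 4.1. Cotangent stacks

A *presentation* $P$ consists of a smooth morphism $B'\to B$ from an affine derived scheme and a closed immersion $i\colon B'\to V$ into a smooth affine variety with étale coordinates. Put $S'=S\times_BB'$ and
$$\mathfrak Z=S'\times_{T^*B'}T^*V|_{B'}=\operatorname{Tot}_{B'}\operatorname{fib}(i^*\Omega_V\to\mathbb L_{B'/B}).$$
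This is an affine derived scheme. Its points are the covectors in $T^*V|_{B'}$ that annihilate the image of $H^0(\mathbb T_{B'/B})$. The inclusion $Z\subset T^*V\times\{t=0\}$ is a chart.

The map $\mathfrak Z\to S'$ is a torsor under the vector bundle stack $\operatorname{Tot}(\mathbb L_{B'/V}[-1])$. It is smooth and surjective with contractible fibres. Hence $\Gamma(S',\mathbb P_S)\cong\Gamma(Z,\mathbb P_S)$. Moreover, $K_{\mathfrak Z/S}=K_B\otimes K_{B'/B}^2\otimes K_V^{-1}$, and the coordinates trivialize $K_V$.

**Theorem 4.1.** *The functor $\mu_{B/T^*B}$ is an equivalence.*

*Proof.* By [KS, 6.6.1], the functor $G\mapsto G\boxtimes R_{\{0\}}$ identifies $\mu sh_V$ with the microsheaves supported on $T^*V\times\{t=0\}$. Global sections of $\mu sh_V$ are sheaves on $V$. Constructibility and perversity are detected by the microsupport and the generic microstalks [KS, 8.5.5 and 10.3.12].

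Therefore $\Gamma(S',\mathbb P_S)$ is the category of $F_P\in\mathrm{Perv}^{K_B}(B')$ with $SS(i_*F_P)\subset Z$.

For the zero section we have $L_{\mathfrak Z}=\operatorname{Tot}(\mathbb L_{B'/V}[-1])$, with atlas $\mathfrak Y=B'\times\mathbb A^m$. Take for $y$ the coordinates of $\mathbb A^m$. Then $N_x=\mathbb C^m$, so every normalized $f$ is generating. It vanishes on $B'\times\mathbb A^m$ because $u=0$. Thus $\phi$ is the pullback of $F_P$, and the same holds after stabilization.

It follows that $\mu_{B/S}\colon\Gamma(S',\mathbb P_S)\to\mathrm{Perv}^{K_B}(B')$ is isomorphic to $\mathcal F\mapsto F_P$. It is fully faithful, and so is its limit over $B'$.

It remains to show that the pullback $F$ of an object on $B$ satisfies $SS(i_*F)\subset Z$. Let $v\in T_bB'$ come from $H^0(\mathbb T_{B'/B,b})$. Local sections of an atlas of $B'\times_BB'$ give a family $a_s$ of local automorphisms of the analytic space $B'$ over $B$, with $a_0=\mathrm{id}$ and $\partial_sa_s(b)|_{s=0}=v$. Extend $a_s$ to $V$. The family $a_s^*i_*F$ is constant, so every covector in $SS(i_*F)$ at $b$ annihilates $v$. ∎

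### 4.2. Perverse pullbacks

We use two descriptions from [KKPS].

**(K1)** Let $X\to V$ carry an oriented relative d-critical structure. Let $Y=\mathrm{Crit}_{U/V}(f)$ be a critical chart smooth over $X$, of the parity of the induced orientation. On $Y$, the perverse pullback of $G$ is $\bigoplus_a\varphi_{f-a}(G|_U)\otimes Q$. Here $Q$ is the torsor of isomorphisms from the orientation to $K_{U/V}$.

For smooth morphisms of charts or bases, the transition map is smooth base change. For the addition of two squares, it is a constant multiple of the Thom–Sebastiani map. These operations locally relate any two charts. See [KKPS, 3.23, 3.25, 5.10, 5.15–5.18 and 5.24].

**(K2)** Let $\pi\colon X\to B'$ carry an oriented relative exact $(-1)$-shifted symplectic structure. Let $\bar\pi\colon i_*X\to V$ be its symplectic pushforward along a closed immersion $i$. Then $\bar\pi^\varphi i_*F$ is the pullback of $\pi^\varphi F$ along the smooth map $i_*X\to X$. On critical charts this isomorphism is proper base change. See [KKPS, Proposition 6.12] and its proof.

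**Theorem 4.2.** *For an exact Lagrangian $L\to T^*B$ with projection $\pi\colon L\to B$, there is a natural isomorphism $\mu_{L/T^*B}\cong\pi^\varphi\circ\mu_{B/T^*B}$.*

*Proof.* **Step 1: a fixed presentation.** The Lagrangian $L_{\mathfrak Z}\to T^*V$ is the symplectic pushforward of $L\times_BB'$ along $i$. An algebraic critical chart $(U,f)$ for it, with relative étale coordinates $y$, is a generating chart. Since $t=0$, our functor on this chart is
$$\bigoplus_a\varphi_{f-a}\bigl((i_*F_P)|_U\bigr).$$

We next match the twists. By [KKPS, Theorem 3.33 and Proposition 6.6], the isomorphism $K_{U/V}^2\cong\mathcal K$ used in (K1) is given at each point, up to sign, by the discriminant of the Hessian and the self-duality of $\bar E_0$. The same is true of $\nu$, by the proof of Lemma 3.2. Hence $(dy)^2=\kappa\nu$ for a locally constant sign $\kappa$.

Changes of coordinates preserve $\kappa$, because they are locally isotopic to the identity. The other moves, including those in Step 2, add standard summands to the complexes. They change $\kappa$ by signs depending only on dimensions. Since $L$ is connected, $\kappa$ itself depends only on dimensions. Fixing its square roots identifies our twist with $Q$.

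Together with (K1) and (K2), this gives an isomorphism $\mu_{L/S}\mathcal F\cong\pi^\varphi F_P$ on each chart. It is independent of $y$, since the sheaf and the function do not change along a path of coordinate systems on $U$.

Both constructions use smooth base change for smooth morphisms and Thom–Sebastiani for stabilization. So these isomorphisms agree up to constants depending only on dimensions. By Remark 1.5 they glue over $L_{\mathfrak Z}$. The fibres of $L_{\mathfrak Z}\to L\times_BB'$ are contractible, so we obtain
$$\vartheta_{P,L}\colon\ \mu_{L/S}\mathcal F|_{L\times_BB'}\cong\pi^\varphi F_P.$$
Perverse pullback for the zero section is the identity. We can therefore define
$$\Theta_P=\pi^\varphi(\vartheta_{P,B})^{-1}\circ\vartheta_{P,L}\colon\ \mu_{L/S}\mathcal F|_{L\times_BB'}\cong\pi^\varphi\mu_{B/S}\mathcal F|_{L\times_BB'}.$$

**Step 2: changing the presentation.** Consider two moves $P\rightsquigarrow P'$.

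- **(a)** Base change along a smooth morphism $V'\to V$, with any coordinates on $V'$.
- **(b)** Replace $V$ by $V\times\mathbb A^1$, embedding $B'$ in $V\times\{0\}$.

These locally relate any two presentations. Indeed, a smooth morphism to $B'$ extends locally to a smooth morphism to $V$. So we need only compare two immersions $i_1,i_2$ of the same $B'$. Extend the coordinates $q_2\circ i_2$ to functions $h$ on $V_1$. The étale map $(v_1,v_2)\mapsto(v_1,\,q_2(v_2)-h(v_1))$ carries $(i_1,i_2)$ to $(i_1,0)$. The same applies with the indices exchanged.

For each move we find an isomorphism $F_P\cong F_{P'}$, independent of $L$, under which $\vartheta_{P,L}$ and $\vartheta_{P',L}$ agree up to a constant depending only on dimensions.

For (a), first append relative coordinates to those of $V$. The new chart is then the product chart of Proposition 2.3. So $F_{P'}$ is the pullback of $F_P$, and both constructions use smooth base change. Other coordinates are reached locally by a path along which the sheaf and the generating function stay fixed.

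For (b), we have $\mathfrak Z'=\mathfrak Z\times\mathbb A^1$. Let $v$ be the new coordinate on $V\times\mathbb A^1$. The new chart embeds the line $\mathbb A^1$ as the cotangent fibre $\{v=0\}$, whereas the product chart embeds it as the zero section. The generating functions
$$g_s=vy-sy^2/2,\qquad 0\le s\le1,$$
start at the cotangent fibre. At $s=1$ we have $g_1=v^2/2-(y-v)^2/2$. Changes of $y$ and $t$, isotopic to the identity, turn this into the stabilized zero section chart. Extend the path accordingly.

Let $\mathcal O_s$ be the flat family along this path that ends at $R_{\{t=0\}}$. Fix an identification of its initial value with $R_{\{v=t=0\}}$. These data do not involve $P$ or $L$. Since the chart of $Z$ has $t=0$, the family $i_*F_P\boxtimes\mathcal O_s$ is flat. It gives $F_P\cong F_{P'}$.

For a generating function $f$ over $V$, consider the Thom–Sebastiani map
$$\varphi_f(i_*F_P\boxtimes R)\boxtimes\varphi_{t+g_s}(\mathcal O_s\boxtimes R)\longrightarrow\varphi_{f+t+g_s}(i_*F_P\boxtimes\mathcal O_s\boxtimes R).$$
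By Lemma 3.3 it is a morphism of flat families. At the zero section end it is the isomorphism for move (iii). At the other end, $t+g_0$ vanishes on the support of $\mathcal O_0\boxtimes R$. There the map is the base change isomorphism used in (K1) and (K2).

The discrepancy between $\vartheta_{P,L}$ and $\vartheta_{P',L}$ is therefore the transport of the rank one factor $\varphi_{t+g_s}(\mathcal O_s\boxtimes R)$, times the normalizing constants. It depends only on dimensions.

The isomorphism $F_P\cong F_{P'}$ cancels in the definition of $\Theta$. Thus the maps $\Theta_P$ agree up to constants depending only on $\dim(B'/B)$ and $\dim V$. By Remark 1.5 we may rescale them to agree, and they then glue over $L$. ∎

This completes the proof of Theorem A.
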